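\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath}
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lem}[thm]{LEMMA}
\newtheorem{cor}[thm]{COROLLARY}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\sA}{{\mathsf A}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\bb}{{\mathsf b}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\Vatt}{V_{\mathrm{att}}}
\newcommand{\Vrep}{V_{\mathrm{rep}}}
\newcommand{\mph}{m_{\mathrm{phys}}}

\begin{document}

\title{\bf Sharp Binding Energies and Mass Renormalization in
Nonrelativistic Quantum Electrodynamics with a Large Cutoff}
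\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lieb and Loss bounded the binding energy of nonrelativistic electrons,
minimally coupled to the quantized radiation field, by a multiple of
$\Lambda^{6/7}$, where $\Lambda$ is the ultraviolet cutoff. We determine its
actual behavior for large $\Lambda$ and any fixed coupling. For one or two
electrons and arbitrary nuclei it is given asymptotically by the
electrostatics of an explicit rigid ball of charge. For hydrogenic ions it is
asymptotic to $0.789\ldots Z\alpha^{8/7}m^{1/7}\Lambda^{6/7}$, which fixes the
bare mass as an explicit multiple of $\Lambda^{-6}$. For any number of
electrons we lower the constant of Lieb and Loss, show that the total
ionization energy of every atom has the order $\Lambda^{6/7}$, and find the
leading term of the self-energy uniformly in the particle number.
\end{abstract}

\section{Introduction}

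An electron coupled to the quantized radiation field carries a cloud of
photons whose energy diverges with the ultraviolet cutoff $\Lambda$. This
self-energy cannot be observed. The observable quantity is the binding energy
$\Delta E$, the amount by which the ground state energy drops when the Coulomb
forces are turned on. A nonperturbative renormalization of the mass requires
knowing how $\Delta E$ depends on $\Lambda$ and on the bare mass $m$.

Lieb and Loss \cite{LL02} proved the basic estimate. For $N$ electrons whose
self-energy $E_0(N)$ is large, their Theorem 2.1 reads
\begin{equation}\label{LL}
\Delta E(N)/N\le \kappa\alpha\sqrt{2mE_0(N)/N}\ ,
\end{equation}
where $\kappa$, given in (\ref{kappa}), depends on the largest nuclear charge.
In \cite{LL00} they had placed $E_0(N)/N$ between multiples of $\Lambda^{3/2}$
and $\Lambda^{12/7}$. Hence $\Delta E/N\le C\Lambda^{6/7}$, and the bare mass
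that reproduces the observed binding energy is at least of order
$\Lambda^{-6}$. In the other direction, Griesemer, Lieb and Loss \cite{GLL}
showed that the field never weakens the binding of one electron:
\begin{equation}\label{GLL}
\Delta E(1)\ge \tfrac12 m\alpha^2Z^2
\end{equation}
for a nucleus of charge $Z$. This bound does not grow with $\Lambda$ at all.
Finer results, such as \cite{HS}, require the coupling $\alpha$ to be small in
a way that depends on $\Lambda$.

Much more is now known about a single \emph{free} electron. Bach and Hach
\cite{BH} reduced its energy in product states to a variational problem.
Futakuchi \cite{F1} recently proved that this problem gives the true leading
term of $E_0(1)$, of order $\Lambda^{12/7}$, and then \cite{F2} that the mass
defined by the curvature of the dispersion relation grows at least like
$\Lambda^{8/7-\eps}$. These papers treat neither nuclei nor several electrons.
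The binding energy is smaller than the self-energy by a factor
$\Lambda^{-6/7}$, so it lies well inside the error term of \cite{F1}.

We prove the following for fixed $\alpha>0$ and $\Lambda/m\to\infty$.

\noindent$\bullet$ If $N$ does not exceed the number $q$ of spin states, we
obtain the exact asymptotics of $\Delta E(N)$ for any nuclei (Theorem
\ref{few}). With $q=2$ this covers hydrogen, helium and all two-electron
molecules. In particular,
\begin{equation}\label{hyd}
\Delta E(1)=(0.789\ldots+o(1))\,Z\alpha^{8/7}m^{1/7}\Lambda^{6/7}\ ,
\end{equation}
and this determines the bare mass (Corollary \ref{mass}).

\noindent$\bullet$ For all $N$ and all nuclei, the right side of (\ref{LL})
can be multiplied by $\sqrt{3/7}+o(1)$. The energy needed to remove the
nucleus from any atom is exactly of order $\Lambda^{6/7}$ (Theorem \ref{many}).

\noindent$\bullet$ We find the leading term of $E_0(N)$ uniformly in $N$
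(Theorem \ref{self}). The exponent is $12/7$, as Lieb and Loss expected, but
$E_0(N)$ is not linear in $N$.

The picture is that the electrons occupy a bubble in which the fluctuations of
the vector potential are suppressed. To bind them we must hold the bubble near
a nucleus. Localizing the electrons would cost energy of order
$\Lambda^{12/7}$. We localize the field instead, using only the position of
the wall of the bubble, and this costs $o(\Lambda^{6/7})$.

Several ideas come from earlier work. A Hardy inequality in the field
variables appears in \cite{LL00}. Its use block by block, with the sharp
constant, is in \cite{F1}. Locating the electron by a shallow level set of its
photon cloud is the method of \cite{F2}, and localization in the field
variables was used for the polaron in \cite{BS}. The new ingredients are a
magnetic estimate that respects the Pauli principle, a field inequality that
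holds in very large volumes, and a partition of unity that turns these into
binding energies. We use no theorem of \cite{BH,F1,F2}.

For $N>q$ we do not obtain the exact constant in the binding energy. We give
no rates of convergence, and we do not treat the two other models of
\cite{LL02}, which contain $\sigma\cdot B$ and the Dirac operator.

With $\hbar=c=1$ and $p=-i\nabla$, the Hamiltonian is
\begin{equation}
H_N=\frac1{2m}\sum_{j=1}^N\big(p_j+\sqrt\alpha A(x_j)\big)^2+H_f+\alpha V_c
\end{equation}
on $\bigwedge^NL^2(\R^3;\mathbb C^q)\otimes\mathcal F$, where $\mathcal F$ is
the photon Fock space, $H_f=\sum_\lambda\int|k|a^*_\lambda(k)a_\lambda(k)dk$,
and
\[
A(x)=\frac1{2\pi}\sum_{\lambda=1}^2\int_{|k|\le\Lambda}
\frac{\epsilon_\lambda(k)}{\sqrt{|k|}}
\big(a_\lambda(k)e^{ik\cdot x}+a^*_\lambda(k)e^{-ik\cdot x}\big)dk
\]
with transverse polarization vectors $\epsilon_\lambda(k)$. There are $K$
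nuclei with charges $Z_k>0$ at points $R_k$, and
$V_c=\Vatt+\Vrep+\sum_{k<l}Z_kZ_l|R_k-R_l|^{-1}$ with
\[
\Vatt=-\sum_{j,k}\frac{Z_k}{|x_j-R_k|}\ ,\qquad
\Vrep=\sum_{i<j}\frac1{|x_i-x_j|}\ .
\]
As in \cite{LL02}, $E(N)$ is the ground state energy of $H_N$, $E_0(N)$ is the
ground state energy with $V_c$ omitted, and $\Delta E(N)=E_0(N)-E(N)$.

The size of the bubble and its ratio to the cutoff length will be
\begin{equation}\label{ell}
\ell=\Big(\frac{9\pi^3}{\alpha m\Lambda^6}\Big)^{1/7},\qquad
L=\Lambda\ell=\Big(\frac{9\pi^3\Lambda}{\alpha m}\Big)^{1/7}.
\end{equation}
Throughout, $\alpha$ and $q$ are fixed, and $o(1)$ refers to $L\to\infty$
unless a sequence is specified.

\section{Self-Energy (limiting problem)}

This section concerns the functional that governs the limit. Let $\gamma\ge0$
be an operator on $L^2(\R^3)$ with $\Tr(1+p^2)\gamma<\infty$ and density
$\rho$. We define
\begin{gather}
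\cK(\gamma)=\inf_{\cA\in C_c^\infty(\R^3;\R^3)}\Tr\,(p+\cA)^2\gamma\ ,\qquad
\cE(\gamma)=\cK(\gamma)+2\int\sqrt\rho\ ,\\
e_N=\inf\{\cE(\gamma):\ 0\le\gamma\le q,\ \Tr\gamma=N\}\ .
\end{gather}
The infimum over $\cA$ appears because a magnetic field on the scale of the
bubble costs no energy at leading order. For fermions it cannot be discarded
by the diamagnetic inequality. We also need the truncated functional
\[
\cE_M(\gamma)=\cK(\gamma)+\int U_M\ ,\qquad U_M=\min(2\sqrt\rho,\,M\rho)\ .
\]

Write $\gamma(x,x')=\langle u(x'),u(x)\rangle$, where $u$ is an $H^1$ function
with values in a Hilbert space, so that $\rho=|u|^2$. For an $N$-electron wave
function $\psi$ we take $u(x)=\sqrt N\psi(x,\cdot)$, the dot standing for all
other variables including all spins. Then $0\le\gamma\le q$.

Let $D=\nabla+i\cA$ and $j=\operatorname{Im}\langle u,Du\rangle$. Splitting
$Du$ into its components along $u$, along $iu$, and orthogonal to both gives
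\begin{equation}\label{split}
|Du|^2=\big|\nabla|u|\big|^2+|(\nabla u)^\perp|^2+|j|^2/\rho\ .
\end{equation}
(All terms vanish almost everywhere on $\{\rho=0\}$.) Only the last term
depends on $\cA$. The infimum of its integral is zero, because $C_c^\infty$ is
dense in $L^2(\rho\,dx)$. Therefore
\begin{equation}\label{K}
\cK(\gamma)=\int\big|\nabla|u|\big|^2+|(\nabla u)^\perp|^2\ .
\end{equation}
The diamagnetic and magnetic Lieb--Thirring inequalities \cite{LS} give
\begin{equation}\label{LT}
\cK(\gamma)\ge\big\|\nabla|\psi|\big\|_2^2\ ,\qquad
\cK(\gamma)\ge c\,q^{-2/3}\int\rho^{5/3}\ ,
\end{equation}
where $|\psi|^2$ includes the sum over spins.

\begin{lem}[General $N$]\label{gen}
(a) The infimum $e_N$ is unchanged if $\gamma$ is required to have integer
eigenvalues and a range spanned by $C_c^\infty$ functions. Moreover,
$e_{N+N'}\le e_N+e_{N'}$ and $cN\le e_N\le e_1N$, where $c>0$ depends only on
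$q$.

(b) If $0\le\gamma\le q$, $\Tr\gamma=N$ and $t\ge2/M$, then
\begin{equation}\label{vol}
e_N+2t\,|\{\sqrt\rho>t\}|\le(1+e_1t)\,\cE_M(\gamma)\ .
\end{equation}
\end{lem}

\begin{proof}
Let $0\le\gamma\le q$ and $\Tr\gamma\le N$, and let $S_k$ be the sum of the
first $k$ eigenvalues. For $\theta$ uniformly distributed in $(0,1)$, replace
the $k$th eigenvalue by
$\lfloor S_k+\theta\rfloor-\lfloor S_{k-1}+\theta\rfloor$. This writes $\gamma$
as an average of operators with eigenvalues in $\{0,\dots,q\}$ and trace at
most $N$. Since $\cE$ is concave, such operators suffice in the definition of
$e_N$. For fixed $\cA$, their finitely many eigenfunctions can be approximated
in $H^1\cap L^1$ by orthonormal $C_c^\infty$ functions. Disjoint translates
then give subadditivity. The lower bound follows from (\ref{LT}) and
$\rho\le\rho^{5/3}+\rho^{1/2}$.

The same averaging, with $e_n\ge e_N-e_1(N-n)$ for $0\le n\le N$, gives
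\begin{equation}\label{lip}
\cE(\gamma)\ge e_N-e_1(N-\Tr\gamma)\ .
\end{equation}
For (b), replace $u$ by $(1-t/|u|)_+u$. The new operator $\gamma_t$ is at most
$q$, and $\cK(\gamma_t)\le\cK(\gamma)$ by (\ref{K}). Since $U_M=2\sqrt\rho$
where $\sqrt\rho>t$,
\begin{equation}\label{cut}
\cE(\gamma_t)\le\cE_M(\gamma)-2t|\{\sqrt\rho>t\}|\ ,\qquad
N-\Tr\gamma_t\le\int\min(\rho,2t\sqrt\rho)\le t\int U_M\ .
\end{equation}
Now apply (\ref{lip}) to $\gamma_t$.
\end{proof}

For $N=1$, (\ref{K}) reduces the problem to the scalar functional
$\cE(f)=\|\nabla f\|_2^2+2\|f\|_1$ of \cite{BH,Ha}. Optimizing over dilations
turns it into the sharp Nash inequality. Carlen and Loss \cite{CL} (see also
\cite{BDS}) showed that the optimizers of that inequality are exactly the
multiples, translates and dilates of $v(x)-v|_{|x|=1}$, extended by zero, where
$v$ is the first nonconstant radial Neumann eigenfunction of the unit ball.

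Let $\xi=4.4934\ldots$ be the first positive root of $\tan\xi=\xi$, and put
$\mu=(10\pi\xi^3/3)^{2/7}=7.0923\ldots$. Then the nonnegative normalized
minimizers are the translates of
\begin{equation}\label{phi}
\phi(x)=\frac1\mu\Big(1-\frac{\sin(\sqrt\mu|x|)}{\sqrt\mu|x|\cos\xi}\Big)
\ \text{ for }\sqrt\mu|x|<\xi\ ,\qquad\phi(x)=0\ \text{ otherwise.}
\end{equation}
Indeed, $\|\phi\|_2=1$, $\|\nabla\phi\|_2^2=3\mu/5$ and $\|\phi\|_1=2\mu/5$, so
the dilation is the optimal one and $e_1=7\mu/5=9.929\ldots$. By scaling,
\begin{equation}\label{nash}
\cE(f)\ge e_1\|f\|_2^{10/7}\ .
\end{equation}
For $f\ge0$ with $\|f\|_2^2=N$, equality holds only for the translates of
$\sqrt N\phi_N$, where $\phi_N(x)=N^{-3/14}\phi(N^{-1/7}x)$. We set
$\Phi_y=\prod_{j=1}^N\phi_N(x_j-y)$.

\begin{lem}[The case $N\le q$]\label{stab}
If $N\le q$, then $e_N=N^{5/7}e_1$. If normalized wave functions $\psi_n$
satisfy $\cE_{M_n}(\gamma_n)\to e_N$ with $M_n\to\infty$, then
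$\inf_y\||\psi_n|-\Phi_y\|_2\to0$.
\end{lem}

\begin{proof}
The value of $e_N$ follows from (\ref{K}) and (\ref{nash}), since
$N|\phi_N\rangle\langle\phi_N|\le q$. We may pass to subsequences freely. Put
$f_n=(\sqrt{\rho_n}-2/M_n)_+$. By (\ref{cut}), $\|f_n-\sqrt{\rho_n}\|_2\to0$
and $\cE(f_n)\to e_N$.

The $f_n$ are bounded in $L^1$ and $L^6$ and do not tend to zero in $L^2$, so
$|\{f_n>c\}|\ge c$ for some $c>0$. After translations they converge weakly in
$H^1$, and almost everywhere, to some $f\ne0$ \cite[Chapter 8]{An}. By the
Brezis--Lieb lemma and (\ref{nash}), with $a=\|f\|_2^2$,
\[
N^{5/7}e_1=\cE(f)+\lim\cE(f_n-f)\ge e_1\big(a^{5/7}+(N-a)^{5/7}\big)\ .
\]
Hence $a=N$. After one more translation $f=\sqrt N\phi_N$, and $f_n\to f$ in
$H^1\cap L^1$.

It follows that $\rho_n\to f^2$ in $L^1$ and
$\limsup\cK(\gamma_n)\le e_N-2\|f\|_1=\|\nabla f\|_2^2$. By (\ref{LT}),
$|\psi_n|$ converges in $L^2$ to a symmetric $\Phi\ge0$ with density $f^2$ and
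$\|\nabla\Phi\|_2\le\|\nabla f\|_2$. For $u=\sqrt N\Phi(x,\cdot)$, identity
(\ref{split}) forces $(\nabla u)^\perp=0$. Since $u$ is real, $u/|u|$ is
constant on the ball $\{f>0\}$. Thus $\Phi$ has the factor $\phi_N(x_1)$, and
$\Phi=\Phi_0$ by symmetry.
\end{proof}

\section{Self-Energy (quantized field)}

We now compare $E_0(N)$ with $e_N$. The case $N=1$ of the next theorem is due
to Futakuchi \cite{F1}.

\begin{thm}[Self-energy of $N$ electrons]\label{self}
Uniformly in $N$,
\begin{equation}
E_0(N)=(1+o(1))\frac{e_N}{2m\ell^2}
=(1+o(1))\frac{e_N}{2(9\pi^3)^{2/7}}\,\alpha^{2/7}m^{-5/7}\Lambda^{12/7}\ .
\end{equation}
\end{thm}

In all the remaining proofs, lengths are measured in units of $\ell$ and
energies in units of $1/\ell$. The cutoff becomes $L$. With
$\sA=\sqrt\alpha A$ and $\sB=\curl\sA$, the Hamiltonian is $H^0+\alpha V_c$,
where
\begin{equation}
H^0=g\sum_j(p_j+\sA(x_j))^2+H_f\ ,\qquad
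g=\frac1{2m\ell}=\frac{\beta n^2}4\ ,\quad\beta=2\pi\alpha\ ,\quad
n=\frac{L^3}{3\pi^2}\ .
\end{equation}
Here $n$ is the number of photon modes per unit volume. Note that $g$ is of
order $L^6$, whereas the Coulomb energy is of order one.

Let $P$ be the projection onto divergence-free fields with $|k|\le L$. Photons
with $|k|>L$ are free and may be dropped. In the Schr\"odinger representation
$\mathcal F=L^2(d\mathbb P_0)$, where $\mathbb P_0$ is the centered Gaussian
measure on smooth fields for which $\sA(f)=\int\sA\cdot f$ has variance
$\beta\langle f,|k|^{-1}Pf\rangle$. In this representation
\begin{equation}\label{dir}
\langle\Psi,H_f\Psi\rangle=\beta\int\|\nabla_{\!\sA}\Psi\|^2d\mathbb P_0\ ,
\end{equation}
the gradient being taken in $PL^2(\R^3;\R^3)$.

A normalized state $\Psi$ defines the probability measure
$\|\Psi(\cdot,\sA)\|^2d\mathbb P_0$, with expectation $\EE$. It also defines
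the random wave function $\psi=\Psi(\cdot,\sA)/\|\Psi(\cdot,\sA)\|$, to which
$u$, $\gamma$ and $\rho$ will refer. With $D=\nabla+i\sA$,
\[
\langle H^0\rangle=g\,\EE\int|Du|^2+\langle H_f\rangle\ge g\,\EE\cK\ .
\]

We call $\Psi$ \emph{confined} if there are $N$ balls of radius $L^4$ whose
union contains all the electrons. With or without Coulomb potentials, there
are confined states whose energy exceeds the ground state energy by at most
$CNL^{-2}$. To see this, take a normalized $\chi$ supported in a ball of radius
$L^4$ with $\|\nabla\chi\|_2^2\le CL^{-8}$. As in \cite{LL03}, use the IMS
formula with the symmetric functions
\[
\Big(\frac1{N!}\sum_{\pi\in S_N}\prod_j\chi(x_j-y_{\pi(j)})^2\Big)^{1/2},
\qquad y\in\R^{3N}.
\]
By Schwarz's inequality the localization error is at most
$gN\|\nabla\chi\|_2^2$, and some $y$ does at least as well as the average.

The following lemma is the basis of everything below.

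\begin{lem}[Reduction to the limiting problem]\label{key}
For each $L$ one can choose a number $M$, with $M\to\infty$ as $L\to\infty$, a
tiling of $\R^3$ by cubes $Q$, and finite rank orthogonal projections $\Pi_Q$
on $L^2(Q;\R^3)$, with the following property. Put
\begin{gather}
W(x)=|Q|^{-1}\|\Pi_Q\sA\|_2^2\qquad(x\in Q)\ ,\\
\cD=\min(W,M)\rho+W^{-1}\one_{W\le M}-U_M\ \ge0\ .
\end{gather}
Let $\Psi$ be confined, and let $\Omega$ be the union of the cubes that meet
its $N$ balls. Then, uniformly in $N$ and $\Psi$,
\begin{equation}\label{keyineq}
\EE\Big[\cE_M(\gamma)+\int_\Omega\min(\cD,1)\Big]
\le(1+o(1))\,g^{-1}\langle H^0\rangle+o(1)N\ .
\end{equation}
\end{lem}

The positivity of $\cD$ comes from $W\rho+W^{-1}\ge2\sqrt\rho$. We first deduce
the theorem and then prove the lemma.

\begin{proof}[Proof of Theorem \ref{self}]
The lower bound follows from (\ref{keyineq}), from (\ref{vol}) with $t=2/M$,
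and from $e_N\ge cN$.

For the upper bound we use product states, as in \cite{LL00,BH}. Fix $N$, an
operator $\gamma$ as in Lemma \ref{gen}(a), and $\cA\in C_c^\infty$. Such a
$\gamma$ belongs to a Slater determinant. A gauge transformation of the
orbitals replaces $\cA$ by its divergence-free part, which is the uniform limit
of $P\cA$. For the photons take a normalized even function $\Theta(\sA)$ and
apply the Weyl operator that shifts $\sA$ by $P\cA$. Terms linear in the field
have zero expectation, so the energy is
\begin{equation}\label{trial}
g\Tr(p+P\cA)^2\gamma+\frac1{4\beta}\|\curl P\cA\|_2^2
+\Big\langle\Theta,\Big(H_f+g\int\rho|\sA|^2\Big)\Theta\Big\rangle\ .
\end{equation}
The middle term is $O(1)$.

Let $\varphi\ge\sqrt\rho$ be a Schwartz function and write
$P\varphi^2P=\sum s_k^2|f_k\rangle\langle f_k|$ with real orthonormal $f_k$.
Then $\int\varphi^2|\sA|^2=\sum s_k^2\sA(f_k)^2$. Choose
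\[
\Theta\propto\exp\Big(-\frac1{4\beta}\sum_{k\le J}c_k\sA(f_k)^2\Big)\ ,\qquad
c_k=2\sqrt{g\beta}\,s_k\ .
\]
Under $\Theta^2d\mathbb P_0$ the variance of $\sA(f_k)$ is at most $\beta/c_k$
for $k\le J$, and at most its vacuum value for $k>J$. Using (\ref{dir}) and
letting $J\to\infty$, we bound the infimum of the last term in (\ref{trial}) by
\begin{equation}\label{trn}
\sum_k\Big(\frac{c_k}4+\frac{g\beta s_k^2}{c_k}\Big)
=\frac{2g}n\|\varphi P\|_1\ .
\end{equation}
Here and in the next paragraph, norms of operators are Schatten norms.

We take $\varphi=w^2$, where $w$ is real, $\hat w\in C_c^\infty$,
$w^2\ge\sqrt\rho$ and $\int w^2\le\int\sqrt\rho+\eps$. Such a $w$ exists
because $\sqrt\rho$ is continuous with compact support. The range of $wP$ lies
in that of the projection $P'$ onto $|k|\le L+O(1)$. Hence
\[
\|w^2P\|_1\le\|wP\|_2^2+\|wP'\|_2\,\|(1-P)wP\|_2\ .
\]
The first term equals $n\int w^2$, and $\|wP'\|_2^2=O(L^3)$. If $P(k)$ is the
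symbol of $P$, then $\|(1-P)wP\|_2^2$ is a constant times
\[
\iint|\hat w(k')|^2\operatorname{tr}\big[(1-P(k+k'))P(k)\big]\,dk\,dk'\ ,
\]
which is $o(L^3)$ by scaling $k$ and dominated convergence. This proves
$E_0(N)\le g(e_N+o(1))$ for each fixed $N$.

For uniformity, place several such clusters far apart, adding their classical
fields $P\cA$ and their functions $\varphi$. At fixed $L$, the first two terms
of (\ref{trial}) become additive as the distances tend to infinity, and
(\ref{trn}) is subadditive. So the upper bounds just proved may be added.
Choose $N_0$ with $e_{N_0}/N_0\le\inf_N e_N/N+\eps$. For $N\ge N_0/\eps$, use
$\lfloor N/N_0\rfloor$ clusters of $N_0$ electrons and leave the others single.
This gives $E_0(N)\le g(e_N+C\eps N)$ for all $L$ beyond a value independent of
$N$. Only finitely many $N$ remain.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Fix $0<\eps<1/2$ and $M\ge1$. We prove (\ref{keyineq}) with both factors $o(1)$
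replaced by an absolute constant times $\eps$, for $L\ge L_0(\eps,M)$. The
lemma follows by letting $\eps\to0$ and $M\to\infty$ slowly enough. In this
proof, $C$ and $o(1)$ may depend on $\eps$ and $M$ but not on $N$ or $\Psi$.

\emph{Step 1: the projections.} For the moment let the cutoff be $1$. Let $\Pi$
project onto the closure of $\curl C_c^\infty((0,s)^3)$. A transverse plane
wave $w=\epsilon_\lambda(k)e^{ik\cdot x}$ is the curl of a plane wave $w'$ of
amplitude $1/|k|$. For $\theta\in C_c^\infty((0,1)^3)$, comparing $w$ with
$\curl(\theta(x/s)w')$ on the cube gives
\[
\|\Pi w\|_2^2\ge s^3-2s^3\int_{(0,1)^3}(1-\theta)^2
-2s|k|^{-2}\|\nabla\theta\|_2^2\ .
\]
Now $\Tr\Pi P=(2\pi)^{-3}\sum_\lambda\int_{|k|\le1}\|\Pi w\|_2^2dk$. Choose
$\theta$ close to $1$, then $s$ large, and then pass to a finite-dimensional
subspace. We obtain real orthonormal fields $f_k=\curl v_k$, $k=1,\dots,d$,
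with $v_k\in C_c^\infty((0,s)^3)$ and $d\ge20$, such that the matrix
$G_{kl}=\langle f_k,Pf_l\rangle$ satisfies
\[
\nu:=\Tr G-2\ge(1-\eps)s^3/3\pi^2\ .
\]
We have $0<G\le1$, because the Fourier transform of a nonzero, compactly
supported field cannot vanish on a ball.

Return to the cutoff $L$ and tile $\R^3$ by cubes of side $s/L$. Let $f_{Q,k}$
be the translate of $L^{3/2}f_k(Lx)$ to $Q$, and let $\Pi_Q$ project onto the
span of these $d$ fields. The matrix $G$ is unchanged and
$\nu\ge(1-\eps)n|Q|$. The set $\Omega$ contains at most $CNL^{15}$ cubes.

\emph{Step 2: the cost of a small field.} We claim that
\begin{equation}\label{step2}
(1-\eps)^2g\,\EE\int_\Omega W^{-1}\one_{W\le M}
\le(1+\eps)^2\langle H_f\rangle+o(1)N\ .
\end{equation}
Let $h_Q$ be the form (\ref{dir}) with only the derivatives in the directions
$Pf_{Q,k}$ retained. Bessel's inequality gives $\sum_Qh_Q\le H_f$.

For a given $Q$, decompose $\sA=\sA'+\sum\zeta_kPf_{Q,k}$ with $\zeta\in\R^d$
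independent of $\sA'$ under $\mathbb P_0$. The density of $\zeta$ is
proportional to $\exp(-\zeta\cdot\Gamma\zeta/2\beta)$. Here
$\Gamma_{kl}=\langle f_{Q,k},|k|Pf_{Q,l}\rangle$ is $L$ times a fixed positive
definite matrix. For fixed $\sA'$ and fixed electron variables, multiplication
by the square root of this density turns $h_Q$ into the oscillator
\[
h=-\beta\Delta_\zeta+|\Gamma\zeta|^2/4\beta-\tfrac12\Tr\Gamma
\qquad\text{on }L^2(\R^d)\ .
\]
The vector $X=(\sA(f_{Q,k}))_k$ has the form $X'+G\zeta$, and $|X|^2=W|Q|$. The
field $Y=\nu X/2|X|^2$ satisfies
$\operatorname{div}_\zeta Y\ge\nu^2/2|X|^2$ because $G\le1$. Hardy's inequality
$-\Delta\ge\operatorname{div}Y-|Y|^2$ therefore gives
\[
h+\tfrac12\Tr\Gamma\ \ge\ T:=\frac{\beta\nu^2}{4|X|^2}\one_{W\le M}
\ \ge\ (1-\eps)^2g|Q|\,W^{-1}\one_{W\le M}\ .
\]

The constant $\frac12\Tr\Gamma$ is too large to be summed over $\Omega$. To
remove it, split a unit vector $F\in L^2(\R^d)$ as $F_<+F_>$, according to
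whether $h$ is below or above $\Tr\Gamma/2\eps$. Then
$\langle F_>,TF_>\rangle\le(1+\eps)\langle F,hF\rangle$. The part $F_<$ is a
combination of a fixed finite set of oscillator eigenfunctions in the variable
$L^{1/2}\zeta$, so $|F_<|^2\le CL^{d/2}$. Also
$\int T\,d\zeta\le C|Q|^{(d-2)/2}$ for every $X'$. Thus
$\langle F_<,TF_<\rangle\le CL^{3-d}$, and by Schwarz's inequality
\[
T\le(1+\eps)^2h+CL^{3-d}\ .
\]
Summing over the cubes of $\Omega$ proves (\ref{step2}), since $d\ge20$.

\emph{Step 3: large fields are rare.} Call $Q$ \emph{wild} if
$\int_Q|\sB|^2>L^7|Q|$, and let $\Omega_w$ be the union of the wild cubes in
$\Omega$. Each component $\sB_i(x)$ is a single mode $\bb+\bb^*$, with
$[\bb,\bb^*]$ a constant times $L^4$ and
$\sum_i\int\bb^*\bb\,dx=\beta H_f$.

On the orthogonal complement of $\ker\bb$ we have
$\sB_i^2\le4\bb^*\bb+2[\bb,\bb^*]\le6\bb^*\bb$ as forms. On $\ker\bb$ the
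variable $\sB_i$ has its Gaussian vacuum distribution. Hence
\[
\sB_i^2\,\one_{\sB_i^2>L^5}\le12\,\bb^*\bb+Ce^{-cL}\ .
\]
The left side, summed over $i$ and integrated over a wild cube, exceeds
$(L^7-3L^5)|Q|$. Integrating over $\Omega$, we find
\begin{equation}\label{step3}
g\,\EE|\Omega_w|\le CL^{-1}(\langle H_f\rangle+N)\ .
\end{equation}

\emph{Step 4: the magnetic estimate.} Fix $\sA$ and a cube $Q$ that is not
wild. Put $m_Q=\int_Q\rho$, $k_Q=\int_Q|Du|^2$ and $J_Q=\int_Q|j|^2/\rho$. We
claim that
\begin{equation}\label{step4}
J_Q+\eps k_Q\ge\big((1-\eps)^3\min(W,M)-o(1)\big)m_Q\ .
\end{equation}
We may assume $\eps k_Q<Mm_Q$. Let $\bar u$ be the mean of $|u|$ over $Q$ and
put $a=(1-\eps)\bar u$. Since $\int_Q|\nabla|u||^2\le k_Q$, Poincar\'e's
inequality gives $\bar u^2|Q|\ge(1-CL^{-2})m_Q$. So, for large $L$,
\[
a^2|Q|\ge(1-\eps)^3m_Q\ ,\qquad k_Q\le Ca^2|Q|\ .
\]
Sobolev's inequality $\||u|-\bar u\|_{L^6(Q)}^2\le Ck_Q$ then shows that
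$\{|u|<a\}\cap Q$ has measure at most $C|Q|^3$.

Let $z=u/\max(|u|,a)$. Then $|z|\le1$, with equality outside that small set,
and $|Dz|\le|Du|/a$. The current
$j_z=\operatorname{Im}\langle z,Dz\rangle=j/\max(\rho,a^2)$ satisfies
$\int_Q|j_z|^2\le J_Q/a^2$. The standard identity
\[
\partial_1(j_z)_2-\partial_2(j_z)_1
=|z|^2\sB_3+2\operatorname{Im}\langle D_1z,D_2z\rangle
\]
and its cyclic permutations hold in the sense of distributions for $z\in H^1$,
by approximation. It follows that
\[
\int_Q|\sB-\curl j_z|\le Ca^{-2}k_Q+C|Q|^{3/2}\|\sB\|_{L^2(Q)}
\le C|Q|+CL^{7/2}|Q|^2\ .
\]
Choose a unit vector $f=\curl v$ in the range of $\Pi_Q$ with
$\sA(f)=(W|Q|)^{1/2}$. Here $v\in C_c^\infty(Q)$ and
$\|v\|_\infty\le CL^{1/2}$. Since $|Q|=s^3L^{-3}$,
\[
(W|Q|)^{1/2}=\int f\cdot j_z+\int v\cdot(\sB-\curl j_z)
\le a^{-1}J_Q^{1/2}+CL^{-1/2}|Q|^{1/2}\ .
\]
Thus $J_Q\ge a^2|Q|(W^{1/2}-CL^{-1/2})_+^2$, which proves (\ref{step4}).

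\emph{Step 5: conclusion.} By (\ref{split}), (\ref{K}) and (\ref{step4}),
\[
\cK(\gamma)+(1-\eps)^3\int_{\Omega\setminus\Omega_w}\min(W,M)\rho
\le(1+\eps)\int|Du|^2+o(1)N\ .
\]
On $\Omega\setminus\Omega_w$ we bound $U_M+\min(\cD,1)$ by
$\min(W,M)\rho+W^{-1}\one_{W\le M}$ and use this inequality together with
(\ref{step2}). On $\Omega_w$ we bound it by
$2\sqrt\rho+1\le\eps\rho+2/\eps$ and use (\ref{step3}). Since $\rho$ vanishes
outside $\Omega$, the sum of these estimates is the required inequality.
\end{proof}

Lieb and Loss asked in \cite{LL00} whether $E_0(N)=NE_0(1)$. For $q\ge2$,
Lemmas \ref{gen} and \ref{stab} give $e_N\le(2^{5/7}+N-2)e_1<Ne_1$ for all
$N\ge2$. So the answer is no when $\Lambda/m$ is large: electrons gain energy
of order $\Lambda^{12/7}$ by sharing a bubble.

\section{Binding Energy (few electrons)}

In this section we determine $\Delta E(N)$ for $N\le q$. With $\phi$ from
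(\ref{phi}), define the constants
\[
b=\int\frac{\phi(x)^2}{|x|}dx
=\frac{4\pi}{\mu^3}\int_0^\xi\Big(1-\frac{\sin s}{s\cos\xi}\Big)^2s\,ds
=1.764\ldots,\qquad
b'=\iint\frac{\phi(x)^2\phi(x')^2}{|x-x'|}dx\,dx'\ .
\]
By Newton's theorem the potential of $\phi^2$ is largest at the origin, and
$b'<b$. Let
\begin{equation}
\mathcal V=\min_{y\in\R^3}\langle\Phi_y,V_c\Phi_y\rangle\ ,\qquad
\text{with the nuclei placed at the points }R_k/\ell\ .
\end{equation}

\begin{thm}[Binding energy for $N\le q$]\label{few}
Fix $N\le q$ and $Z_1,\dots,Z_K$. Then, uniformly in the positions of the
nuclei,
\begin{equation}
\Delta E(N)=-\frac\alpha\ell\big(\mathcal V+o(1)\big)\ .
\end{equation}
In particular, for a single nucleus of charge $Z$,
\begin{equation}\label{atom}
\Delta E(N)=N^{6/7}\Big(bZ-\frac{N-1}2b'+o(1)\Big)
\frac{\alpha^{8/7}m^{1/7}\Lambda^{6/7}}{(9\pi^3)^{1/7}}\ .
\end{equation}
\end{thm}

\begin{proof}
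The nuclear repulsion is a constant, and we remove it from both sides. The
remaining positions are arbitrary and may depend on $L$. Steps 1--3 are valid
for every fixed $N$ and will be used again in Section 5.

\emph{Step 1: states of low energy.} Let $V$ be one of $0$, $\Vatt$, $\Vrep$
and $\Vatt+\Vrep$. By Hardy's inequality and (\ref{LT}),
\begin{equation}\label{hardy}
\|V\psi\|_2\le C\cK(\gamma)^{1/2},\qquad\text{and so}\qquad
|\langle V\rangle|\le C\big(g^{-1}\langle H^0\rangle\big)^{1/2}.
\end{equation}
By an \emph{approximate ground state} of $H^0+\alpha V$ we mean a confined
state whose energy is within $o(1)$ of the infimum. By (\ref{hardy}) and
Theorem \ref{self}, such a state has
$\langle H^0\rangle=E_0(N)+O(1)=g(e_N+o(1))$. Inequality (\ref{vol}) gives
$\cE_M\ge e_N-o(1)$ for every value of the field. Lemma \ref{key} therefore
yields
\begin{equation}\label{low}
\EE|\cE_M(\gamma)-e_N|\to0\ ,\qquad\EE\int_\Omega\min(\cD,1)\to0\ .
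\end{equation}

\emph{Step 2: the field reveals the bubble.} Fix $0<t<1$ and a smooth function
$0\le\eta\le1$ with $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. Put
\[
\sigma=\one_\Omega\,\eta(\sqrt{tW})\ ,\qquad S=\{x\in\Omega:W<4/t\}\ .
\]
These depend on $\sA$ alone, and $\sigma$ vanishes outside $S$.

Let $L$ be so large that $M\ge4/t$. Where $W\le M$ we have
$\cD\ge(1-W\sqrt\rho)^2/W$, and elsewhere $\cD\ge M\rho-2\sqrt\rho$. Hence
$\cD\ge t/16$ on $S\cap\{\sqrt\rho\le t/8\}$, and $\cD\ge t$ on
$\{W>1/t,\ \sqrt\rho\ge2t\}$. By (\ref{low}), the inclusions
\begin{equation}\label{incl}
\{\sqrt\rho\ge2t\}\subset\{\sigma=1\}\subset S\subset\{\sqrt\rho>t/8\}
\end{equation}
hold up to sets whose expected volume tends to zero. Now (\ref{vol}) and
(\ref{low}) give a bound that is \emph{independent of} $t$:
\begin{equation}\label{S}
\EE\big(|S|-\tfrac12e_1e_N\big)_+\to0\ .
\end{equation}

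\emph{Step 3: localization of the field.} Fix a ball $\cB$ centered at the
origin, an integer $r\ge1$, and $\delta>0$. For $y\in\R^3$ let
\[
F_y=\frac1{|\cB|}\int_{y+\cB}\sigma\ ,\qquad
\cN=\delta^2+\int F_y^{2r}dy\ ,\qquad
\chi_y=\frac{F_y^r}{\sqrt\cN}\ ,\qquad\chi_*=\frac\delta{\sqrt\cN}\ .
\]
These are smooth functions of finitely many field variables, and
$\int\chi_y^2dy+\chi_*^2=1$. The ranges of the $\Pi_Q$ are mutually orthogonal,
so
\[
\|\nabla_{\!\sA}F_y\|^2\le\frac{t\|\eta'\|_\infty^2}{|\cB|^2}
\sum_{Q\subset S}\frac{|Q\cap(y+\cB)|^2}{|Q|}
\le\frac{t\|\eta'\|_\infty^2}{|\cB|^2}\,|S\cap(y+\cB)|\ .
\]
Normalizing a vector divides the length of its derivative by at least its norm.
Since $F_y\le1$, we obtain
\[
\int\|\nabla_{\!\sA}\chi_y\|^2dy+\|\nabla_{\!\sA}\chi_*\|^2
\le\frac{r^2}{\delta^2}\int\|\nabla_{\!\sA}F_y\|^2dy\le C_{r,\delta}\,t\,|S|\ .
\]

Let $\Vatt^y$ be the attraction of the nuclei translated by $y$. This
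translation does not change $E(N)$. Use $\chi_y\Psi$ as a trial state for the
nuclei translated by $y$, and $\chi_*\Psi$ for the original ones, dropping the
attraction in the latter case. Functions of $\sA$ commute with every term
except $H_f$. The IMS formula for (\ref{dir}), together with (\ref{S}), gives
\begin{equation}\label{pin}
E(N)\le\langle H^0+\alpha\Vrep\rangle
+\alpha\,\EE\int\chi_y^2\,\langle\psi,\Vatt^y\psi\rangle\,dy
+C_{r,\delta,N}\,t+o(1)\ .
\end{equation}

\emph{Step 4: the upper bound on $\Delta E$.} Now let $N\le q$. By (\ref{low})
and Lemma \ref{stab}, every approximate ground state has a random center $y_0$
with $\EE\||\psi|-\Phi_{y_0}\|_2^2\to0$. (A measurable choice can be made from
a countable dense set.) By (\ref{hardy}),
\begin{equation}\label{repl}
|\langle\psi,V\psi\rangle-\langle\Phi_{y_0},V\Phi_{y_0}\rangle|
\le C(1+\cK^{1/2})\,\||\psi|-\Phi_{y_0}\|_2
\end{equation}
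for all positions of the nuclei, and the right side tends to zero in mean.
Applying this to an approximate ground state of the full Hamiltonian, and using
$\langle H^0\rangle\ge E_0(N)$, we get
$E(N)\ge E_0(N)+\alpha\mathcal V-o(1)$.

\emph{Step 5: the lower bound on $\Delta E$.} Translate the nuclei so that
$v(y)=\langle\Phi_y,\Vatt\Phi_y\rangle$ is minimal at $y=0$. The function $v$
is bounded and Lipschitz, uniformly in the positions of the nuclei. Let $\Psi$
be an approximate ground state of $H^0$ and take $\cB=\{\phi_N>0\}$. By
(\ref{pin}) and (\ref{repl}),
\begin{equation}\label{last}
E(N)\le E_0(N)+\alpha\langle\Phi_0,\Vrep\Phi_0\rangle
+\alpha\,\EE\int\chi_y^2\,v(y_0-y)\,dy+C_{r,\delta,N}\,t+o(1)\ .
\end{equation}
We also have $\EE\|\sqrt\rho-\sqrt N\phi_N(\cdot-y_0)\|_2^2\to0$. So
(\ref{incl}) and Chebyshev's inequality give
\[
\limsup_{L\to\infty}\EE\|\sigma-\one_{y_0+\cB}\|_1
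\le|\{0<\sqrt N\phi_N<3t\}|\ ,
\]
and the right side tends to zero with $t$.

Let $F^0_y=|\cB\cap(y+\cB)|/|\cB|$. Then
$\int|F_y^{2r}-(F^0_{y-y_0})^{2r}|dy\le2r\|\sigma-\one_{y_0+\cB}\|_1$. As
$L\to\infty$ and then $t\to0$, the error terms in (\ref{last}) disappear, and
the expectation there may be replaced by
\[
\frac{\int(F^0_y)^{2r}v(-y)\,dy}{\delta^2+\int(F^0_y)^{2r}dy}\ .
\]
Finally let $\delta\to0$ and then $r\to\infty$. The continuous, compactly
supported function $F^0$ attains its maximum only at $0$. The quotient
therefore approaches $v(0)$, uniformly in the positions of the nuclei. Hence
$E(N)\le E_0(N)+\alpha\mathcal V+o(1)$.

Formula (\ref{atom}) follows from the scaling of $\phi_N$ and (\ref{ell}).
\end{proof}

For $N=1$, (\ref{atom}) is (\ref{hyd}). For $Z=1$ and $q=2$ it is about ten
times smaller than the bound obtained by inserting the exact self-energy into
(\ref{LL}). We can now carry out the renormalization proposed in \cite{LL02}.

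\begin{cor}[The bare mass]\label{mass}
Fix $Z$ and $\mph>0$, and let $N=K=1$. For every $\Lambda$ the equation
$\Delta E(1)=\frac12\mph\alpha^2Z^2$ has a solution $m$. As $\Lambda\to\infty$,
all solutions satisfy
\begin{equation}
m=(1+o(1))\frac{9\pi^3}{(2b)^7}\,\frac{Z^7\alpha^6\mph^7}{\Lambda^6}\ ,\qquad
\frac{9\pi^3}{(2b)^7}\approx0.041\ .
\end{equation}
\end{cor}

\begin{proof}
Both $E(1)$ and $E_0(1)$ are concave in $1/m$, so $\Delta E(1)$ is continuous
in $m$. It tends to $0$ as $m\to0$ by (\ref{atom}), and to infinity as
$m\to\infty$ by (\ref{GLL}). Hence a solution exists. By (\ref{GLL}) every
solution has $m\le\mph$, so $L\to\infty$ with $\Lambda$. Then Theorem \ref{few}
gives $\ell\to2b/(\mph\alpha Z)$, and we solve (\ref{ell}) for $m$.
\end{proof}

Thus the power $\Lambda^{-6}$ in the lower bound of \cite{LL02} is the true
one. The renormalized theory is not Schr\"odinger's, however. If $m$ is fitted
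to hydrogen, the radius $\xi\ell/\sqrt\mu$ of the electron's charge
distribution tends to about $5.95$ Bohr radii. The binding energy of a
one-electron ion is then proportional to $Z$ rather than to $Z^2$.

The mass defined by binding grows like $\Lambda^{6/7}$ at fixed $m$. By
\cite{F2}, the curvature mass exceeds it by a factor that tends to infinity. So
the two definitions of the mass compared in \cite{LL02} are asymptotically
inequivalent.

\section{Binding Energy (many electrons)}

We turn to arbitrary $N$. Let $Z=\max Z_k$ and
\begin{equation}\label{kappa}
\kappa=\tfrac\pi2Z+2.2159\,q^{1/3}Z^{2/3}+1.0307\,q^{1/3}\ .
\end{equation}
The input for (\ref{LL}) was the stability inequality of \cite{LLS}: on
antisymmetric wave functions, and for every vector potential $\cA$,
\begin{equation}\label{stabm}
V_c\ge-\kappa\sum_j|p_j+\cA(x_j)|\ .
\end{equation}

For $N\ge2$ the quantity $\Delta E$ need not be positive, as (\ref{atom}) shows
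for small $Z$. The reason is that free electrons share a bubble and so cannot
escape their mutual repulsion. We therefore also consider, for $K=1$, the total
ionization energy
\[
I(N)=E_{\mathrm{rep}}(N)-E(N)\ .
\]
Here $E_{\mathrm{rep}}(N)$ is the ground state energy with the nucleus removed
but with $\Vrep$ retained. Note that $I(1)=\Delta E(1)$ and
$I(N)\ge\Delta E(N)$.

\begin{thm}[Binding energy for all $N$]\label{many}
(a) Fix $Z$. Uniformly in $N$, in $K$, in the charges $Z_k\le Z$ and in the
positions of the nuclei,
\begin{equation}
\frac{\Delta E(N)}N\le\Big(\sqrt{3/7}+o(1)\Big)\,\kappa\alpha
\sqrt{2mE_0(N)/N}\ .
\end{equation}
(b) Let $K=1$. There are constants $c,C>0$, depending only on $q$, such that
for every $N$ and every $Z>0$
\begin{gather}
cZ\le\liminf_{L\to\infty}\frac{\ell I(N)}\alpha
\le\limsup_{L\to\infty}\frac{\ell I(N)}\alpha\le CZN^{2/3}\ ,\label{ion}\\
\liminf_{L\to\infty}\frac{\ell\,\Delta E(N)}\alpha\ge cZ-CN^2\ .\label{del}
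\end{gather}
\end{thm}

\begin{proof}
(a) We may assume $\Delta E(N)>0$. Take a confined state with energy at most
$E(N)+o(1)N$. Apply (\ref{stabm}) and Schwarz's inequality to $\psi$, and
minimize over $\cA$. This gives
\begin{equation}\label{a1}
\langle V_c\rangle\ge-\kappa\sqrt{N\,\EE\cK}\ .
\end{equation}
Since $\EE\cK\le g^{-1}\langle H^0\rangle$, Theorem \ref{self} implies
$\langle H^0\rangle\le g(e_N+o(1)N)$. By Lemma \ref{key},
\[
\EE\cK+\EE\int U_M\le e_N+o(1)N\ .
\]
For fixed $0<\lambda<1$, apply (\ref{vol}) to the dilate of $\gamma$ with
density $\lambda^3\rho(\lambda x)$. Use the truncation parameter
$M'=\lambda^{-3/2}M$ and $t=2/M'$. The result is
\[
\lambda^2\,\EE\cK+\lambda^{-3/2}\,\EE\int U_M\ge e_N-o(1)N\ .
\]
The last two inequalities yield
\[
\EE\cK\le\frac{\lambda^{-3/2}-1}{\lambda^{-3/2}-\lambda^2}\,e_N+o(1)N\ ,
\]
and the fraction tends to $3/7$ as $\lambda\to1$. Now insert this and
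(\ref{a1}) into $\Delta E(N)\le-\alpha\langle V_c\rangle+o(1)N$. In the
original units $2mE_0(N)=(1+o(1))e_N/\ell^2$, so (a) follows.

(b) Put the nucleus at the origin. Splitting the integral at an optimal radius
and using H\"older's inequality and (\ref{LT}),
\[
\int\frac\rho{|x|}\le CN^{1/6}\Big(\int\rho^{5/3}\Big)^{1/2}
\le CN^{1/6}\cK^{1/2}\ .
\]
In an approximate ground state of the atom, $\EE\cK\le e_1N+o(1)$ by
(\ref{low}). Using this state as a trial state for $E_{\mathrm{rep}}$ proves
the upper bound in (\ref{ion}).

For the lower bound, apply (\ref{pin}) to an approximate ground state of
$H^0+\alpha\Vrep$, with $r=\delta=1$ and $\cB$ the unit ball. With
$m_y=\int_{y+\cB}\rho$,
\begin{equation}\label{b1}
I(N)\ge\alpha Z\,\EE\Big[\cN^{-1}\int F_y^2m_y\,dy\Big]-C_Nt-o(1)\ .
\end{equation}
By (\ref{low}), (\ref{incl}) and (\ref{S}), with probability tending to one,
\[
\cE_M\le CN\ ,\qquad\cN\le1+|S|\le CN\ ,\qquad\int\rho(1-\sigma)\le CtN\ .
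\]
For the last of these we used $\rho\le tU_M$ on $\{\sqrt\rho<2t\}$, and
$\|\rho\|_3\le C\cK$ on the exceptional set in (\ref{incl}).

H\"older's and Sobolev's inequalities give
$\int_{y+\cB}\rho\sigma\le CF_y^{2/3}\|\sqrt\rho\|_{H^1(y+\cB)}^2$. On the
event above we thus have, for every $\theta>0$,
\[
\int_{\{F_y\le\theta\}}m_y\,dy\le C(t+\theta^{2/3})N\ .
\]
On the other hand, $\int m_y\,dy=|\cB|N$. So there is a $\theta$, depending
only on $q$, such that $\int F_y^2m_y\,dy\ge\frac12\theta^2|\cB|N$ for all
small $t$. The expectation in (\ref{b1}) is therefore at least $c-o(1)$.
Letting $t\to0$ completes the proof of (\ref{ion}).

Finally, Hardy's inequality and (\ref{LT}) give
$\langle\psi,\Vrep\psi\rangle\le N^2(\cK/N)^{1/2}$. An approximate ground state
of $H^0$ then shows that $E_{\mathrm{rep}}(N)-E_0(N)\le C\alpha N^2+o(1)$.
This implies (\ref{del}).
\end{proof}

Since $\alpha/\ell$ is a constant times $\alpha^{8/7}m^{1/7}\Lambda^{6/7}$,
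part (b) shows that the power of $\Lambda$ obtained by Lieb and Loss cannot be
lowered for any $N$.

The dependence on $N$ in (b) is crude. We expect the upper bound in (\ref{ion})
to have the correct order, and (\ref{del}) does not decide the sign of
$\Delta E$ for neutral atoms with $N>q$. To extend Theorem \ref{few} to these
atoms by our method, one would need to know the minimizers of $\cE$. In
particular one would need to know that they are determined by their supports,
because the support is all that the localization (\ref{pin}) resolves at
negligible cost.

\end{document}
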